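# Transonic bow shocks ahead of a given blunt body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence of a detached bow shock for the steady full Euler equations, ahead of a prescribed blunt body, when the density ratio across a normal shock is large. The body may be planar or axisymmetric. The sphere and the circular cylinder are included. The flow has a stagnation point, a bounded subsonic pocket, a sonic line and a supersonic outflow, and it is real-analytic across the sonic line. We derive the Newton–Busemann pressure law and the classical stand-off formulas with error bounds. We also solve the inverse problem with prescribed surface pressure in this regime, and construct global flows with a supersonic far field. The main observation is that the mixed-type linearized problem is coercive on a suitable complex contour around the body arc.

## 1. Introduction

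### 1.1 Previous results

Chen, Pu and Zhang [1] determine a wedge, and the flow past it, from the surface pressure. Their shock is attached, their flow is supersonic, and their data are small perturbations of constants. A blunt nose destroys all three features. The shock detaches, the gas comes to rest at the nose, and a rotational flow accelerates through a sonic line of unknown position. This is the *blunt-body problem*. It has a large formal and numerical literature [6–9].

The existence theorems for detached shocks known to us are the following.

- Chen, Christoforou and Jegdić [2] treat a bounded domain ahead of a sharp wedge.
- Bae and Xiang [3] treat a given convex blunt wedge at large Mach number, with a shock of strong type at infinity. They discuss the full Euler system as an open problem in [4].
- Elling [5] constructs, for every adiabatic exponent and supersonic Mach number, infinitely many convex blunt wedges with a shock of weak type at infinity. The wedge is an output of the construction.

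All of these concern planar *potential* flow that is *subsonic everywhere* behind the shock. Smooth passage through a sonic line is known for shock-free potential flow in nozzles [10, 11]. The Newton–Busemann law has been obtained for measure-valued solutions of the limiting equations [12]. Convergence of exact solutions to that limit is known for straight wedges and cones [13].

### 1.2 New results

We consider the steady Euler equations

$$\operatorname{div}(\rho\mathbf u)=0,\qquad \operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \operatorname{div}\Big(\rho\mathbf u\Big(\frac{|\mathbf u|^2}2+\frac{\gamma p}{(\gamma-1)\rho}\Big)\Big)=0 .$$

The flow is either planar and mirror-symmetric ($j=0$) or axisymmetric in $\mathbb R^3$ ($j=1$), with meridian coordinates $(x,r)$. The free stream is $\rho=1$, $\mathbf u=\mathbf e_x$, $p=1/(\gamma M^2)$, where $\gamma>1$ and $M>1$. The inverse density ratio across a normal shock is

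$$\varepsilon=\mu+\frac{1-\mu}{M^2},\qquad \mu=\frac{\gamma-1}{\gamma+1}.$$

Put $\lambda^2=\int_0^1\varepsilon t^j(t^2+\varepsilon)^{-1/2}dt$. Then $\lambda^2\asymp\varepsilon\log(1/\varepsilon)$ for $j=0$ and $\lambda^2\asymp\varepsilon$ for $j=1$.

The body has meridian $(X(s),Y(s))$, where $s$ is arc length from the nose, $X_s=\sin\phi$ and $Y_s=\cos\phi$. The angle $\phi$ is odd, and $\kappa=\phi_s$ is the curvature. Write $\kappa_0=\kappa(0)$, and let $\nu$ be the distance from the body. Define

$$I(s)=\int_0^sY^j\sin\phi\cos\phi\,ds,\qquad p^0(s,\tilde s)=\cos^2\phi(s)-\kappa(s)\,\frac{I(s)-I(\tilde s)}{Y(s)^j}.$$

The *Newton–Busemann pressure* is $p_N(s)=p^0(s,0)$. Our hypothesis is:

**(H)** The function $\phi$ is real-analytic near $[-\ell,\ell]$, with $\kappa>0$ and $\phi<\pi/2$ on $[0,\ell]$. Moreover $dp_N/ds<0$ on $(0,\ell]$, and $0<p_N(\ell)<e^{-1/2}$.

The number $e^{-1/2}$ is the ratio of sonic to stagnation pressure as $\gamma\to1$. Thus (H) says that the formal surface flow accelerates to supersonic speed without reaching vacuum.

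**Theorem 1 (given body).** *Assume (H). There is $\varepsilon_0>0$ such that the following holds for all $\gamma,M$ with $\varepsilon\le\varepsilon_0$. There are an even analytic function $\Delta>0$ and a solution of the Euler equations that is real-analytic on the closed layer $\{|s|\le\ell,\ 0\le\nu\le\Delta(s)\}$. It satisfies the slip condition on the body. Across $\nu=\Delta(s)$ it is joined to the free stream by the Rankine–Hugoniot and entropy conditions. Furthermore:*

*(a) The nose is the only stagnation point. In $s>0$ the sonic set is a single analytic arc joining the body to the shock. The flow is subsonic between the axis and this arc, and supersonic beyond it.*

*(b) The surface pressure is $p_N(s)+O(\lambda^2)$, uniformly in $s$.*

*(c) The stand-off distance satisfies*
$$\kappa_0\Delta(0)=\frac\varepsilon2\log\frac4{3\varepsilon}+O(\lambda^3)\quad(j=0),\qquad \kappa_0\Delta(0)=\varepsilon+O(\varepsilon^{3/2})\quad(j=1).$$

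No downstream boundary condition is imposed. The solution is locally unique in the holomorphic class of Proposition 6.

**Examples.** For the unit circle $p_N=1-\frac32\sin^2s$, and for the unit sphere $p_N=1-\frac43\sin^2s$. So $\ell$ may be taken arbitrarily close to the zero of $p_N$.

More generally, consider the conic $r^2=2x-(1-c)x^2$, parametrized by the height $y=Y$. Then $\sin\phi=y(1+cy^2)^{-1/2}$ and $\kappa=(1+cy^2)^{-3/2}$. We have $(\kappa y^{-j})_y>-(j+3)\kappa y^{-j-1}$ and $I\le y^{j+1}\sin\phi/(j+1)$. Hence
$$-dp_N/dy=3\kappa\sin\phi+I\,(\kappa y^{-j})_y>0 .$$
Since $p_N\le\cos^2\phi$, hypothesis (H) holds for a suitable $\ell$ on every ellipse and parabola, and on every hyperbola of asymptotic half-angle below $\arcsin e^{-1/4}\approx51^\circ$. This is true for both values of $j$.

The next result solves the inverse problem of [1] for blunt bodies. Write $p_N=p_*(y)$. Since $(I\sin\phi)_y=y^j(1-p_*)$, the formal body is recovered from $p_*$ by

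$$\sin\phi=J\Big(2\int_0^yJ\,y^jdy\Big)^{-1/2},\qquad J=\int_0^y(1-p_*)\,y^jdy. \tag{1.1}$$

**Theorem 2 (given pressure).** *Suppose that the body (1.1) satisfies (H). For small $\varepsilon$ there is an analytic convex body, within $O(\lambda)$ of it in every $C^k[-\ell,\ell]$, that carries an analytic detached-shock solution with property (a) and with surface pressure exactly $p_{\rm stag}\,p_*(r)$. Here $p_{\rm stag}$ is the stagnation pressure behind a normal shock.*

**Theorem 3 (global flows).** *Let an infinite $C^\infty$ body satisfy (H). Suppose that $\kappa\ge0$, $\phi<\pi/2$ and $0<p_N<e^{-1/2}$ for $s\ge\ell$, and that $\kappa=0$ for large $s$. For small $\varepsilon$ there is an infinite smooth body $B_\varepsilon$ with the following properties.*

- *It coincides with the given body for $|s|\le\ell$, and its slope converges uniformly to that of the given body as $\varepsilon\to0$.*
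- *The flow of Theorem 1 extends to an entropy solution in the whole exterior of $B_\varepsilon$. This solution is smooth apart from one detached shock and is supersonic outside the bounded pocket in (a).*
- *Far from the nose the shock is exactly a wedge or a cone. If $j=0$, the body $B_\varepsilon$ is exactly a wedge there too.*

For example, take a unit circle or sphere up to an angle $\ell$ with $\cos^2\ell<e^{-1/2}$ and $p_N(\ell)>0$, and then cut off the curvature over a short interval.

**Limitations.** Small $\varepsilon$ means that $\gamma$ is near $1$ and $M$ is large, and we do not compute $\varepsilon_0$. In Theorem 3 the supersonic afterbody is prescribed only approximately.

### 1.3 Method

We continue the coordinate along the body into the complex plane. Acceleration of the flow gives the type-changing coefficient an imaginary part of definite sign. On a suitable contour around the body arc, the linearized problem is then coercive, and the Lax–Milgram lemma solves it in a Hardy space without loss of derivatives. The stagnation point and the sonic line lie inside the contour and need no separate analysis.

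The scaling comes from formal shock-layer theory [6, 7]. Garabedian and Lieberstein [8] used complex continuation to compute the flow behind a *given* shock. Acceleration is the source of positivity in Kuz'min's real energy estimates [10]. Complex deformations have been applied to linear Keldysh operators by Galkowski and Zworski [14].

Constants in $\lesssim$ and $O(\cdot)$ depend only on the body.

## 2. Reduction to a fixed domain

### 2.1 A coordinate along the body

Fix $\ell_1>\ell$ for which (H) still holds. Put $L=-2\log p_N$ and $\varpi=\mu/\varepsilon\in[0,1]$.

**Lemma 1.** *Let $a=\varpi\cos^2\phi(\tilde s)+1-\varpi$. If $\Lambda_1$ is large, then*
$$se^{\Lambda_1s^2}L_s-2L\ge s^4\quad\text{on }[0,\ell_1],\tag{2.1}$$
*and the function*
$$\Xi(s,\tilde s)=\frac{\tilde s\,e^{\Lambda_1\tilde s^2}\,Y(\tilde s)^j\,a\cot\phi(\tilde s)}{p^0(s,\tilde s)^2}$$
*is nondecreasing in each variable for $0\le\tilde s\le s\le\ell_1$.*

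*Proof.* We have $p_N=1-\frac{j+3}{j+2}\kappa_0^2s^2+O(s^4)$. Hence $L_s\gtrsim s$ and $sL_s-2L=O(s^4)$, which gives (2.1).

Next, $p^0\ge p_N>0$. The derivative $\partial_sp^0$ is affine in $I(\tilde s)$. It is nonpositive at $\tilde s=0$ by (H), and equals $-3\kappa\sin\phi\cos\phi$ at $\tilde s=s$. So $\partial_sp^0\le0$.

Finally, the logarithmic $\tilde s$-derivative of $\tilde s\,a\cot\phi(\tilde s)/(p^0)^2$ is $O(\tilde s)$. It is therefore dominated by $2\Lambda_1\tilde s$. ∎

Define an odd analytic coordinate $z$ by
$$z\,\frac{ds}{dz}=se^{\Lambda_1s^2},\qquad \frac{ds}{dz}(0)=1,$$
and let $z_1=z(\ell_1)$. From now on $s,\phi,Y,\Delta$ are functions of $z$, and a prime means $d/dz$. Put
$$Z=z^2,\qquad D=z^{-1}\partial_z=2\partial_Z .$$

### 2.2 The exact equations

In the coordinates $(z,\nu)$ the meridian metric is $h^2dz^2+d\nu^2$, and
$$h=s'+\phi'\nu,\qquad r=Y+\nu\sin\phi .$$
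Let $u,v$ be the velocity components along the body and away from it, and let $\tau=1/\rho$. The stream function satisfies $d\psi=r^j\rho\,(u\,d\nu-hv\,dz)$. Upstream it equals $r^{j+1}/(j+1)$.

With $(z,\psi)$ as independent variables, conservation of mass and of normal momentum read

$$\nu_\psi=\frac{\tau}{r^ju},\qquad \nu_z=\frac{hv}u,\qquad hr^jp_\psi=\phi'u-v_z. \tag{2.2}$$

Where $u\neq0$, the Euler system is equivalent to (2.2) together with Bernoulli's law and constancy of the entropy on streamlines.

The shock $\nu=\Delta(z)$ has height and angle
$$r_\Delta=Y+\Delta\sin\phi,\qquad \phi_\Delta=\phi-\arctan\frac{\Delta'}{s'+\phi'\Delta}.$$
Put $Q=\cos^2\phi_\Delta$. The Rankine–Hugoniot conditions say that just behind the shock the tangential velocity is $\sin\phi_\Delta$, the normal velocity is $\tau_s\cos\phi_\Delta$, and
$$\tau_s=\varepsilon\Big(\varpi+\frac{1-\varpi}Q\Big),\qquad p_s=\frac{\varepsilon-\mu}{1+\mu}+Q(1-\tau_s).$$
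On the streamline issuing from that shock point we therefore have

$$\tau=\varepsilon T(p,Q),\qquad u^2+v^2=1-Q+\varepsilon G(p,Q), \tag{2.3}$$

where
$$T=\frac{\tau_s}\varepsilon\Big(\frac{p_s}p\Big)^{1/\gamma},\qquad G=\frac{Q\tau_s^2}\varepsilon+2\int_p^{p_s}T\,dp .$$
Since $\mu=\varpi\varepsilon$ and $\gamma=(1+\mu)/(1-\mu)$, these functions are analytic in $(\varepsilon,\varpi)$ up to $\varepsilon=0$. There
$$T=a/p,\qquad G=2a\log(Q/p),\qquad a=\varpi Q+1-\varpi .$$

Label a point of the layer by $(z,t)$, $0\le t\le1$, if its streamline crosses the shock at $\sigma=tz$. Thus $\psi=r_\Delta(\sigma)^{j+1}/(j+1)$, and $Q$ is evaluated at $\sigma$. The body is $t=0$ and the shock is $t=1$, so $\Delta=\nu(\cdot,1)$. Put
$$m=\Big(\frac{r_\Delta(\sigma)}\sigma\Big)^j\Big(\frac zr\Big)^jr_\Delta'(\sigma),\qquad \chi=\frac{t^{j+1}m}h,\qquad A=\Big(\frac{\sin\phi_\Delta(\sigma)}\sigma\Big)^2 .$$
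Then $\psi_t=zt^jr^jm$, $\psi_z=hr^j\chi$ and $1-Q=Zt^2A$. System (2.2) becomes

$$\nu_t=\frac{zt^jm\tau}u,\qquad v=\frac{u\nu_z}h-\chi\tau,\qquad p_t-\chi v_t=\frac{zt^jm}h(\phi'u-v_z). \tag{2.4}$$

### 2.3 Scaling

On the axis $u=0$ and $v=-\chi\tau$. So the pressure there is the root $p_a(\chi)=1+O(\varepsilon)$ of
$$G(p,1)=\varepsilon\chi^2T(p,1)^2,$$
which exists by the implicit function theorem. Note that $p_a(1)=p_s|_{Q=1}$. Put $v_a(\chi)=-\varepsilon\chi T(p_a,1)$. Differentiating $v_a^2=\varepsilon G(p_a,1)$ gives

$$dp_a=\chi\,dv_a. \tag{2.5}$$

Introduce the weights
$$\beta=\sqrt{t^2+\varepsilon},\qquad \theta=\varepsilon/\beta^2,\qquad \eta=\varepsilon/\beta,\qquad b=t^j\beta,\qquad k=\theta b .$$
They satisfy

$$\int_0^1k\,dt=\lambda^2,\qquad kb\le\varepsilon,\qquad \theta t^2\le\varepsilon,\qquad \eta=\sqrt{\varepsilon\theta},\qquad t/\beta=\sqrt{1-\theta}. \tag{2.6}$$

Write
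$$n=D\nu,\qquad p=p_a(\chi)+ZP,\qquad u=z\beta U,\qquad v=\beta V=v_a(\chi)+Z\beta W .$$
Then (2.3) and the middle equation of (2.4) become

$$\Big(1+\frac{Zn^2}{h^2}\Big)U^2-\frac{2\eta\chi Tn}h\,U=(1-\theta)A+\theta\,\frac{G-\varepsilon\chi^2T^2}Z, \tag{2.7}$$

$$V=\frac{ZUn}h-\eta\chi T,\qquad W=\frac{Un}h-\eta\chi\,\frac{T(p,Q)-T(p_a,1)}Z. \tag{2.8}$$

We take the positive root of (2.7). By (2.5), the other two equations of (2.4) become

$$\nu_t=kF,\qquad F=mT/U, \tag{2.9}$$

$$P_t=\chi(\beta W)_t+\frac{bm}h(\phi'U-DV)=\frac{bm}h\big[\phi'U-DV+(1-\theta)W+t\partial_tW\big]. \tag{2.10}$$

The derivatives in (2.10) are total derivatives. The boundary conditions are $\nu=0$ at $t=0$ and $p=p_s$ at $t=1$.

Let $P^0(z,t)=\big(p^0(s(z),s(tz))-1\big)/Z$, which is analytic in $(z,t)$. Direct differentiation gives

$$P^0_t=b\sqrt{1-\theta}\;\Big(\frac mh\phi'\sqrt A\Big)\Big|_{\nu=\Delta=0}. \tag{2.11}$$

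At $t=1$ we have $\Delta=\nu$ and $D\Delta=n$, so $Q$ and $\chi$ are functions of $(z,\nu,n)$. Both equal $1$ at $z=0$. Hence
$$S(z,\nu,n)=\frac{p_s-p_a(\chi)}Z-P^0(z,1)$$
is analytic, and $S(z,0,0)=O(\varepsilon)$. We substitute

$$P=P^0+t^3S(z,\nu,n)+\Pi. \tag{2.12}$$

The unknown is now $\mathbf x=(\nu,\Pi)$, with boundary conditions $\nu|_{t=0}=0$ and $\Pi|_{t=1}=0$.

### 2.4 Regular functions

Put
$$\mathbf g=\big(\nu,\ \Delta(tz),\ (D\Delta)(tz)\big),\qquad w=(\Pi,n,\mathbf g).$$
The quantities $h,m,\chi,A,T,U,V,W,F,S$ are pointwise functions of $z$, of $w$ and of the parameters $(t,\theta,\beta,\varpi)$. We treat these parameters as independent by setting $\varepsilon=\theta\beta^2$ and $\eta=\theta\beta$. By (2.6), as $\varepsilon\to0$ the actual parameters approach, uniformly in $t$, the compact set
$$\mathcal P=\{t,\theta,\varpi\in[0,1],\ \ t\theta=0,\ \ \beta=t\}.$$

Call a function *regular* if it is even in $z$ and holomorphic near $\{z\in[-z_1,z_1]\}\times\{w=0\}\times\mathcal P$.

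All the listed quantities are regular. Indeed, each numerator divided by $Z$ is even and vanishes identically at $z=0$. On $\mathcal P$, at $w=0$, the quantities $h,m,Q,p$ are positive, and (2.7) reduces to

$$U^2=A>0\quad(\theta=0),\qquad U^2=(1-\theta)\kappa_0^2+\theta L/Z>0\quad(t=0). \tag{2.13}$$

We shall use two further facts. A regular function that vanishes for $\theta=0$ is $\theta$ times a regular function. Also, $t\partial_t$ acts on the parameters as the vector field
$$t\partial_t-2\theta(1-\theta)\partial_\theta+(1-\theta)\beta\partial_\beta ,$$
which preserves both regularity and divisibility by $\theta$.

Define $K=F_\Pi|_{w=0}$ and $B=(mU/h^2)|_{w=0}$. Equations (2.9)–(2.10) take the form

$$k^{-1}\nu_t-K\Pi=f,\qquad b^{-1}\Pi_t+B\nu_{zz}=g, \tag{2.14}$$

where $f=F-K\Pi$ and

$$g=\frac mh\big[\phi'U-DV+(1-\theta)W+t\partial_tW\big]+B\nu_{zz}-b^{-1}\partial_t(P^0+t^3S). \tag{2.15}$$

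We abbreviate (2.14) as $\mathcal L\mathbf x=\mathcal N(\mathbf x)$. On the real axis $B>0$, while $K$ changes sign. This is the change of type.

## 3. The contour

**Lemma 2.** *There is a domain $\Omega\supset(-z_1,z_1)$ with analytic boundary, arbitrarily close to this interval, with the following properties. It is symmetric in both axes and strictly star-shaped about $0$. There are a smooth function $\omega:\partial\Omega\to\mathbb C$ and a constant $c>0$ such that, for small $\varepsilon$ and all $t\in[0,1]$,*
$$\operatorname{Re}(\omega/B)\ge c,\qquad \operatorname{Re}(\omega K/\dot z^2)\ge c\qquad\text{on }\partial\Omega .$$
*Here $\dot z$ is the unit tangent of $\partial\Omega$.*

*Proof.* By continuity it suffices to treat parameters in $\mathcal P$. There $T_P=-ZT/p$ and $(U^2)_P=-2\theta a/p$, so
$$K=\frac{ma\,(\theta a-ZU^2)}{(p^0)^2\,U^3}.$$
Put $\tilde K=(Y/z)^jK$ and $\tilde B=(z/Y)^jB$. It suffices to find a multiplier $\tilde\omega$ for $\tilde K,\tilde B$ and then set $\omega=(Y/z)^j\tilde\omega$.

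*Step 1: monotonicity.* We claim that, uniformly on $\mathcal P$,

$$\partial_Z\tilde K\le-c_0<0\ \text{ on }[0,z_1^2],\qquad \tilde K|_{Z=0}\ge0,\qquad \tilde K|_{Z=z_1^2}<0. \tag{3.1}$$

Suppose that $\theta=0$ and $t>0$. Then $-\tilde K=Z\sigma^{-j}\,\Xi(s(z),s(tz))$, and this is $\gtrsim Z$. By Lemma 1,
$$z\partial_z(-\tilde K)\ge(2-j)(-\tilde K)\gtrsim Z .$$

Suppose that $t=0$. Put $E=ZU^2=(1-\theta)\kappa_0^2Z+\theta L$. Then
$$\tilde K=z^3e^L(\theta-E)E^{-3/2}.$$
By (2.1), $d:=zL'-2L\gtrsim Z^2$. Using $zE'=2E+\theta d$, we compute
$$z\partial_z\tilde K=-\frac{e^L}{U^3}\Big[2(1-\theta)\kappa_0^2Z+2LE+\frac dE\Big(E^2-\frac32\theta E+\frac32\theta^2\Big)\Big].$$
The last quadratic is at least $\frac{15}{16}\theta^2$, and $E\lesssim Z$. So the bracket is $\gtrsim(1-\theta+\theta^2)Z\gtrsim Z$.

The signs at the endpoints follow from the formula for $K$ and from $L(z_1)>1$. This proves (3.1).

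It follows that, in a fixed complex neighbourhood of $[0,z_1^2]$,

$$\operatorname{Im}\tilde K<0\quad\text{and}\quad|\arg\tilde B|\le c_1\operatorname{Im}Z\qquad\text{whenever }\operatorname{Im}Z>0. \tag{3.2}$$

*Step 2: the curve.* Let $\Lambda_2=c_1z_1^2$, and let $\partial\Omega$ be the curve
$$z(\vartheta)=z_1\big(\cos\vartheta+i\delta\,\Gamma\sin\vartheta\big),\qquad \Gamma=e^{-\Lambda_2\cos^2\vartheta},$$
with $\delta>0$ small. One checks that $\operatorname{Im}(\bar zz_\vartheta)>0$, so the curve is strictly star-shaped. By symmetry we need only consider $0\le\vartheta\le\pi/2$.

For $0<\vartheta<\pi/2$ we have $\operatorname{Im}Z=2z_1^2\delta\Gamma\sin\vartheta\cos\vartheta>0$. Also $\arg z_\vartheta=\pi-\alpha$, where $0<\alpha<\pi/2$ and
$$\tan\alpha=\delta\Gamma\cot\vartheta\,(1+2\Lambda_2\sin^2\vartheta).$$
Thus $\tan\alpha\ge c_1\operatorname{Im}Z$. For small $\delta$ we also have
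$$\cot\alpha\ge\frac{\sin\vartheta}{\delta(1+2\Lambda_2)}\ge c_1\operatorname{Im}Z .$$
Hence both $2\alpha$ and $\pi-2\alpha$ exceed $c_1\operatorname{Im}Z$. By (3.2), the arguments of $\tilde K/\dot z^2$ and of $1/\tilde B$ lie in $(2\alpha-\pi,2\alpha)$ for all parameters. So $\tilde\omega=e^{i(\pi/2-2\alpha)}$ works at this point.

At $\vartheta=0$ both $\tilde K$ and $\dot z^2$ are negative. At $\vartheta=\pi/2$ we have $Z<0$, so both are positive by (3.1). At these two points $\tilde\omega=1$ works.

Since $\mathcal P$ is compact, a value that works at one point works in a neighbourhood of it. The two conditions are convex in $\tilde\omega$, so a partition of unity completes the proof. ∎

We fix $\Omega$ so thin that all our regular functions are holomorphic near $\overline\Omega$. It does not depend on $\varepsilon$.

## 4. The linear problem

### 4.1 Spaces

Identify $\Omega$ with the unit disc by the conformal map that fixes $0$ and has positive derivative there. This map is odd and extends analytically across the boundary. Let $\zeta$ be the disc variable, and from now on let $\vartheta=\arg\zeta$.

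Let $H^i$ be the space of *even holomorphic* functions $f=\sum f_l\zeta^l$ with
$$\|f\|_i^2=\sum(1+l^2)^i|f_l|^2<\infty .$$
These are the Sobolev norms of the boundary values. So $H^1$ is an algebra of bounded functions, and
$$\|fg\|_2\lesssim\|f\|_1\|g\|_2+\|f\|_2\|g\|_1 .$$
The operator $D$ preserves even holomorphic functions, and $z\ne0$ on $\partial\Omega$. Hence $D:H^{i+1}\to H^i$ is bounded.

We also have

$$\sup_{0\le t\le1}\|f(t\,\cdot)\|_i\lesssim\|f\|_i\quad(i=1,2),\qquad \int_0^1\|f(t\,\cdot)\|_2^2\,dt\lesssim\|f\|_{3/2}^2. \tag{4.1}$$

The first bound is Littlewood's subordination theorem [15], applied to $f$ and its derivatives. That theorem says that composition with a self-map of the disc fixing $0$ does not increase the Hardy norm. For the second bound, strict star-shapedness gives
$$\int_0^1\!\int_{\partial\Omega}t\,|f''(tz)|^2\,|dz|\,dt\asymp\int_\Omega|f''|^2\lesssim\|f\|_{3/2}^2 .$$

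For functions of $(z,t)$ put $|f|_i^2=\int_0^1b\,\|f\|_i^2\,dt$. Let $\mathcal X$ be the Hilbert space of pairs $\mathbf x=(\nu,\Pi)$ with $\nu|_{t=0}=0$, $\Pi|_{t=1}=0$ and finite norm
$$\|\mathbf x\|^2=\int_0^1\Big(b\|\nu\|_3^2+k^{-1}\|\nu_t\|_2^2+k\|\Pi\|_2^2+b^{-1}\|\Pi_t\|_1^2\Big)dt .$$
Let $\mathcal Y$ be the space of pairs $(f,g)$ with norm $|\sqrt\theta f|_2+|g|_1$. Finally, set
$$[\mathbf x]=\sup_t\|(n,\mathbf g)\|_1+|\mathbf g|_2+|t\partial_t(n,\mathbf g)|_1 .$$

**Lemma 3.** *For $\mathbf x\in\mathcal X$,*
$$\sup_t\|w\|_1+|\sqrt\theta\,w|_2+|(n,\mathbf g)|_2+|tw_t|_1\lesssim\|\mathbf x\|, \tag{4.2}$$
$$[\mathbf x]^2\lesssim\|\mathbf x\|\Big(\lambda\|\mathbf x\|+\sup_t\|\nu\|_2\Big)\lesssim\lambda\|\mathbf x\|^2. \tag{4.3}$$

*Proof.* The Cauchy–Schwarz inequality gives $\sup_t\|\Pi\|_1\lesssim\|\mathbf x\|$ and $\int\|\nu_t\|_2\,dt\le\lambda\|\mathbf x\|$. Since $kb\le\varepsilon$, we also have $|\nu_t|_2\lesssim\lambda\|\mathbf x\|$.

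The trace inequality on $[\frac12,1]$, applied to each Fourier coefficient of $n$, gives
$$\|D\Delta\|_{3/2}^2\lesssim\int_{1/2}^1\|n\|_2\big(\|n\|_1+\|n_t\|_1\big)dt\lesssim\|\mathbf x\|\Big(\lambda\|\mathbf x\|+\sup_t\|\nu\|_2\Big).$$
Now apply (4.1) to $\Delta$ and $D\Delta$, and note that $t\partial_t=z\partial_z$ on functions of $tz$. ∎

### 4.2 Solvability

**Proposition 4.** *For small $\varepsilon$, the operator $\mathcal L:\mathcal X\to\mathcal Y$ is an isomorphism and $\|\mathcal L^{-1}\|\lesssim1$.*

*Proof.* For functions on the circle define
$$(F_1,F_2)_*=\int F_1\,\overline{(\Lambda_3^2-\partial_\vartheta^2)F_2}\,d\vartheta .$$
This form is bounded when the two arguments have Sobolev orders $(0,2)$. After an integration by parts it is also bounded for orders $(1,1)$. By Lemma 2, if $\Lambda_3$ is fixed large, then
$$\operatorname{Re}(\omega\Psi/B,\Psi)_*\gtrsim\|\Psi\|_1^2 .$$
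On the circle, $\omega(K\Psi)_{zz}$ equals $\omega Kz_\vartheta^{-2}\Psi_{\vartheta\vartheta}$ plus terms of lower order. So Lemma 2 also gives
$$-\operatorname{Re}(\omega(K\Psi)_{zz},\Psi)_*\ge c'\|\Psi\|_2^2-C\|\Psi\|_1^2 .$$

Let $\mathcal V$ be the space of $\Pi$ with $\Pi|_{t=1}=0$ and squared norm $\int(b^{-1}\|\Pi_t\|_1^2+k\|\Pi\|_2^2)\,dt$. We seek $\Pi\in\mathcal V$ such that, for all $\Psi\in\mathcal V$,

$$\int_0^1\Big[b^{-1}\Big(\frac{\omega\Pi_t}B,\Psi_t\Big)_*-k\big(\omega(K\Pi)_{zz},\Psi\big)_*\Big]dt=\int_0^1\Big[\Big(\frac{\omega g}B,\Psi_t\Big)_*+k(\omega f_{zz},\Psi)_*\Big]dt. \tag{4.4}$$

We have
$$\int k\|\Pi\|_1^2\,dt\le\lambda^2\sup_t\|\Pi\|_1^2\lesssim\lambda^2\|\Pi\|_{\mathcal V}^2 .$$
So for small $\varepsilon$ the left side of (4.4) is uniformly coercive. The Lax–Milgram lemma gives a unique solution, with $\|\Pi\|_{\mathcal V}\lesssim\|(f,g)\|_{\mathcal Y}$.

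Define
$$\nu=\int_0^tk(K\Pi+f)\,dt,\qquad R=\frac{g-\Pi_t/b}B-\nu_{zz}\in H^0 .$$
Integration by parts in $t$ turns (4.4) into $\int(\omega R,\Psi_t)_*\,dt=0$. Take $\Psi=\zeta^{2l}\int_t^1\varrho$, where $l\ge0$ and $\varrho\in C_c^\infty(0,1)$. We find that, for almost every $t$, the function $\omega R$ is orthogonal in $L^2$ of the circle to all of $H^0$. In particular it is orthogonal to $BR$:
$$\int\omega\bar B\,|R|^2d\vartheta=0 .$$
Since $\operatorname{Re}(\omega\bar B)>0$, we get $R=0$. Thus (2.14) holds, and its two equations give the required bounds for $\nu_t$ and $\nu_{zz}$.

Conversely, every solution of (2.14) in $\mathcal X$ satisfies (4.4). This gives uniqueness. ∎

## 5. The nonlinear problem

**Lemma 5.** *On a fixed small ball of $\mathcal X$, the map $\mathcal N$ is differentiable with values in $\mathcal Y$, and*

1. $\|\mathcal N(0)\|\lesssim\lambda$;
2. $\|\mathcal N'(0)\mathbf x\|\lesssim\lambda\|\mathbf x\|+[\mathbf x]$;
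3. $\|\mathcal N'(\mathbf x)-\mathcal N'(0)\|\lesssim\|\mathbf x\|$.

*Proof.* The function $f$ is regular. To describe $g$, note from (2.7)–(2.8) that $U,V,W$ do not depend on $\Pi$ when $\theta=0$. So their $\Pi$-derivatives are divisible by $\theta$.

Expand (2.15) by the chain rule, using (2.11) and the identities
$$\nu_{zz}=n+Z\,Dn,\qquad b^{-1}\partial_t(t^3S)=t^{1-j}\sqrt{1-\theta}\,(3S+t\partial_tS).$$
The result is

$$g=g_0(w)+a_1(w)\sqrt\theta\,D\Pi+a_2(w)\,Dn+a_3(w)\,t\Pi_t+a_4(w)\cdot\big(D\mathbf g,\ tn_t,\ t\mathbf g_t\big), \tag{5.1}$$

with
$$a_1=-\frac{mV_\Pi}{h\sqrt\theta},\qquad a_2=ZB-\frac{mV_n}h,\qquad a_3=\frac{mW_\Pi}h .$$
Each of $g_0,a_1,\dots,a_4$ is a finite sum of regular functions multiplied by bounded functions of $t$.

*Proof of (3).* For any such sum $\mathcal H$, and for $\|w\|_1$ small, the chain rule on the circle gives
$$\|\mathcal H(w)\|_1\lesssim1,\qquad \|\mathcal H(w)-\mathcal H(0)\|_i\lesssim\|w\|_i\quad(i=1,2).$$
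For a variation $\dot w$ we therefore have
$$\|(f_w(w)-f_w(0))\dot w\|_2\lesssim\|w\|_1\|\dot w\|_2+\|w\|_2\|\dot w\|_1 .$$
By (4.2), this proves (3) for $f$.

In (5.1), each factor multiplying an $a_i$ is linear in $\mathbf x$, and its $|\cdot|_1$ norm is $\lesssim\|\mathbf x\|$ by (4.2). Since $H^1$ is an algebra and $\sup_t\|w\|_1\lesssim\|\mathbf x\|$, (3) follows for $g$. The same estimates give differentiability.

*Proof of (2).* Evaluate all coefficients at $w=0$. By definition $f_\Pi=0$. The variable $n$ enters $F$ only through $n^2$, $\eta n$ and $t^3S$. Hence
$$\sqrt\theta f_n=O\big(\sqrt\theta\,(\eta+t^3)\big)=O(\sqrt\varepsilon).$$
The term $f_{\mathbf g}\,\mathbf g$ is bounded by $[\mathbf x]$.

By (2.8), $V_\Pi=O(\eta)$, $W_\Pi=O(\eta)$ and $V_n=ZU/h+O(\eta)$. So $a_1,a_2,a_3=O(\sqrt\varepsilon)$.

Next, $\partial_\Pi g_0=O(\theta)$, and $|\theta\Pi|_1\le\lambda\sup_t\|\Pi\|_1$. The remaining terms of the linearization of (5.1) are bounded by $[\mathbf x]$.

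*Proof of (1).* We have $f(0)=O(1)$. For $w=0$ and $\theta=0$ we have $V=W=S=0$ and $U=\sqrt A$. Together with (2.11), this gives $g(0)=O(\theta)$. Both contributions are $\lesssim(\int b\theta\,dt)^{1/2}=\lambda$. ∎

By Proposition 4, Lemma 5 and (4.3), the derivative of $\mathcal L^{-1}\mathcal N$ at $\mathbf x$ has norm $\lesssim\lambda^{1/2}+\|\mathbf x\|$. The contraction principle gives the following.

**Proposition 6.** *There is $c_2>0$ such that, for small $\varepsilon$, system (2.14) has exactly one solution in $\mathcal X$ with $\|\mathbf x\|\le c_2$. It satisfies*
$$\|\mathbf x\|\lesssim\lambda,\qquad \sup_t\|\Pi\|_1\lesssim\lambda,\qquad \sup_t\|(n,\mathbf g)\|_1\lesssim\lambda^2. \tag{5.2}$$

The system is invariant under $\mathbf x(z,t)\mapsto\overline{\mathbf x(\bar z,t)}$. By uniqueness, the solution is real for real $z$.

## 6. Proof of Theorem 1

The interval $|z|\le z(\ell)$ is a compact subset of $\Omega$. By Cauchy's estimates, the bounds (5.2) hold on it for all $Z$-derivatives.

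**Analyticity.** Fix $\varepsilon$ and regard $\Delta$ as known. All coefficients in (2.9)–(2.10) are analytic functions of $Z$, $\hat t=t^{j+1}$ and $(\nu,n,P)$. The same is true of $k\,dt/d\hat t$ and $b\,dt/d\hat t$.

Append the equation obtained by applying $D$ to (2.9). In (2.10) the coefficient of $P_t$ is $1-\chi\beta W_P=1+o(1)$, so we can solve for $P_{\hat t}$. We obtain an analytic first-order Cauchy–Kovalevskaya system for $(\nu,n,P)$ in the variables $(Z,\hat t)$.

The Cauchy problem for such a system has at most one solution that is holomorphic in $Z$ and $C^1$ in $\hat t$ [16]. Our solution is of this type. Near each value of $\hat t\in[0,1]$ it therefore coincides with the analytic Cauchy–Kovalevskaya solution having the same data.

By (2.9), $\nu_{\hat t}>0$. So $(z,\hat t)\mapsto(z,\nu)$ is an analytic diffeomorphism onto the closed layer, and $\Delta>0$. The functions $p,\tau,v,u/z$ are analytic in $(Z,\nu)$. Hence the flow is analytic in Cartesian coordinates, including on the axis. Equations (2.2)–(2.3) give the Euler system off the axis, and continuity gives it on the axis.

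**Boundary conditions.** At $t=0$ we have $\nu=\chi=0$, so $v=0$.

At $t=1$ we have $p=p_s$, and hence $\tau=\tau_s$. The stream function is continuous across the shock, so the normal velocity is $\tau_s\cos\phi_\Delta$. By (2.3) the tangential velocity is $\pm\sin\phi_\Delta$. It is a positive multiple of $z(h\beta U+nv)$, so the sign is $+$. Thus all the Rankine–Hugoniot conditions hold. The entropy condition holds because $\tau_s<1$.

**(a)** For $z\neq0$ we have $u\ne0$. On the axis $v=-\chi\tau$, which vanishes only at $t=0$. So the nose is the only stagnation point.

The flow is supersonic exactly where the regular function
$$\mathcal M=\frac{u^2+v^2-\gamma p\tau}{\beta^2}=(1-\theta)ZA+\theta(G-\gamma pT)$$
is positive. At $z=0$ it equals $\theta(\varepsilon\chi^2T^2-\gamma pT)<0$. On $\mathcal P$, at $w=0$,
$$\mathcal M=t^{-2}\sin^2\phi(tz)\quad(\theta=0),\qquad \mathcal M=(1-\theta)\kappa_0^2Z+\theta(L-1)\quad(t=0).$$
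In both cases $D\mathcal M>0$ on $[0,z(\ell)]$, and $\mathcal M>0$ at $z(\ell)$. By compactness and (5.2), the same is true for our solution. So for each $t$ there is exactly one positive zero, and it is simple. The implicit function theorem gives the sonic arc.

**(b)** By (2.7), (2.8) and (5.2),
$$\beta W=O(\lambda^2),\qquad DV=O(\lambda^2+\eta),\qquad U=\sqrt{(1-\theta)A|_{w=0}}+O(\theta+\lambda^2).$$
Also $\chi_t$ is bounded, and $P-P^0=O(\lambda^2)$ at $t=1$. Integrate the first form of (2.10) from $t$ to $1$, integrate the term $\chi(\beta W)_t$ by parts, and subtract (2.11). Since $\int b(\theta+\eta)\,dt\lesssim\lambda^2$, we obtain $P-P^0=O(\lambda^2)$. Thus $p=p^0+O(\lambda^2)$ throughout the layer.

**(c)** We have $\Delta(0)=\int kF\,dt$. At $z=0$,
$$F=\frac1{U|_{w=0}}+O(\lambda).$$

For $j=0$, equation (2.7) and the bound $\theta t^2\le\varepsilon$ give $U^2|_{w=0}=\kappa_0^2(1+2\theta)+O(\varepsilon)$. Hence
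$$\kappa_0\Delta(0)=\int_0^1\frac{\varepsilon\,dt}{\sqrt{t^2+3\varepsilon}}+O(\lambda^3)=\frac\varepsilon2\log\frac4{3\varepsilon}+O(\lambda^3).$$

For $j=1$, use $U|_{w=0}=\kappa_0+O(\theta)$, together with $\int k\,dt=\varepsilon+O(\varepsilon^{3/2})$ and $\int k\theta\,dt\le\varepsilon^{3/2}$. ∎

## 7. Proof of Theorem 2

Use the coordinates of the body (1.1). The wall is now the unknown curve $\nu_0=\nu(\cdot,0)$. We fix translations by requiring $\nu_0(0)=0$. The slip condition follows from (2.4), because $\chi=0$ at $t=0$.

Since $p_a(0)=p_{\rm stag}$, the pressure condition at $t=0$ is
$$P=p_a(0)\,\frac{p_*(Y+\nu_0\sin\phi)-1}Z=:P^0(z,0)+S_0(z,\nu_0).$$
Here $S_0$ is regular and $S_0(z,0)=O(\varepsilon)$. Add $(1-t^3)S_0(z,\nu_0)$ to (2.12), and include $\nu_0$ among the components of $\mathbf g$.

Let $\mathcal X'$ have the same norm as $\mathcal X$, with the conditions $\Pi|_{t=0}=\Pi|_{t=1}=0$ and $\nu_0(0)=0$. Let $\bar\nu$ be the mean of $\nu$ over $t\in[\frac12,1]$. Then
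$$\|\bar\nu\|_3\lesssim\|\mathbf x\|,\qquad \sup_t\|\nu-\bar\nu\|_2\le\lambda\|\mathbf x\| .$$
So (4.2), the first inequality of (4.3), and Lemma 5 hold on $\mathcal X'$ with the same proofs.

Proposition 4 also holds on $\mathcal X'$. We solve (4.4) on the subspace $\Pi|_{t=0}=0$. The test functions now show that $R$ is independent of $t$. We then add to $\nu$ the even function $\nu_0$ with $\nu_0''=R$ and $\nu_0(0)=0$.

Combining these facts with Young's inequality gives, for $0\le\varsigma\le1$,

$$\|\mathbf x\|\lesssim\|(\mathcal L-\varsigma\mathcal N'(0))\mathbf x\|+\|\bar\nu\|_2. \tag{7.1}$$

The map $\mathbf x\mapsto\bar\nu\in H^2$ is compact. So these operators are semi-Fredholm, and by continuity of the index they all have index zero.

We claim that $\mathcal L-\mathcal N'(0)$ is bounded below, uniformly for small $\varepsilon$. Suppose not. Then there are $\varepsilon_i\to0$ and unit vectors $\mathbf x_i$ whose images tend to zero. By (7.1) and compactness, along a subsequence $\nu_i\to\nu_*$ in $H^2$, uniformly in $t$. Here $\nu_*\ne0$ is independent of $t$, and $\nu_*(0)=0$.

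Multiply the second component of $\mathcal L\mathbf x-\mathcal N(\mathbf x)$ by $b$ and integrate in $t$. The result is
$$\Phi(\mathbf x)=P|_{t=1}-P|_{t=0}-\int_0^1\frac{bm}h\big[\phi'U-DV+(1-\theta)W+t\partial_tW\big]dt,$$
so $\Phi'(0)\mathbf x_i\to0$.

As in Lemma 5(2), the terms of $\Phi'(0)\mathbf x_i$ that contain $\Pi$, $t\nu_t$ or $tn_t$ are $O(\lambda)$. The other terms converge locally uniformly in $\Omega$ by dominated convergence, since $\theta\to0$ for each $t>0$. Hence $\Phi_0'(0)\nu_*=0$, where $\Phi_0(\Delta)$ denotes $\Phi$ evaluated with $\theta=0$, $\beta=t$ and $\nu\equiv\Delta$.

For these values, $u^2+v^2=\sin^2\phi_\Delta(\sigma)$ and $v/u=\Delta'/h$. Let $\kappa_\Delta$ be the curvature of the curve $\nu=\Delta$. The right side of the last equation in (2.2) then equals $h\kappa_\Delta\sin\phi_\Delta(\sigma)$. Therefore $Z\Phi_0(\Delta)$ is the Newton–Busemann pressure of that curve minus $p_*(r_\Delta)$.

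So the first variation of the Newton–Busemann pressure in the direction $\nu_*$, at fixed height, vanishes. By (1.1), the first variation of $\phi$ at fixed height also vanishes. Hence the horizontal displacement $-\nu_*/\cos\phi$ is constant. It is zero at the nose, so $\nu_*=0$. This contradiction proves the claim.

Thus $\mathcal L-\mathcal N'(0)$ has a uniformly bounded inverse. By Lemma 5(1) and (3), the map
$$\mathbf x\mapsto(\mathcal L-\mathcal N'(0))^{-1}\big(\mathcal N(\mathbf x)-\mathcal N'(0)\mathbf x\big)$$
is a contraction on a fixed small ball. Its fixed point is real and has norm $O(\lambda)$. The proofs of analyticity, of the shock conditions and of (a) in Section 6 apply unchanged. ∎

## 8. Proof of Theorem 3

We extend the shock and then solve a hyperbolic Cauchy problem from the shock towards the body. The notation introduced here is local to this section.

Choose $\ell_0<\ell<\ell_2<\ell_3<\ell_1$ with $p_N(\ell_0)<e^{-1/2}$. Multiply $\Delta$ by a fixed cutoff that equals $1$ for $s\le\ell_2$ and $0$ for $s\ge\ell_3$. Take the resulting infinite curve as the shock.

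Regard $\phi$, $\phi_\Delta$ and $p^0$ as functions of heights. By (5.2), $\phi_\Delta-\phi=O(\lambda^2)$ with all derivatives, and $\phi_\Delta=\phi$ is constant far out.

**The equations.** Use as coordinates the height $y$ and the upstream height $\xi\in[0,y]$ of the streamline. Let $\vartheta$ be the angle of the flow with the $x$-axis, let $q=q(p,\xi)$ be the speed given by (2.3), and let $\alpha=\tau/q=-q_p$. Put $\varrho=(\xi/y)^j$. Conservation of mass and of $x$-momentum read

$$\begin{aligned}\vartheta_\xi+\varrho\alpha\cos\vartheta\,\vartheta_y-\varrho\alpha_p\sin\vartheta\,p_y&=-j\varrho\alpha\sin\vartheta/y,\\ p_\xi+\varrho\alpha\cos\vartheta\,p_y+\varrho q\sin\vartheta\,\vartheta_y&=0.\end{aligned} \tag{8.1}$$

The first equation is the compatibility condition for
$$x_y=\cot\vartheta,\qquad x_\psi=-\frac{\alpha}{y^j\sin\vartheta}, \tag{8.2}$$
where $\psi=\xi^{j+1}/(j+1)$. The shock relations give Cauchy data on $\xi=y\ge y_0:=Y(\ell_0)$.

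Put $\beta=(\sin^2\phi_\Delta(\xi)+\varepsilon)^{1/2}$ and $\theta=\varepsilon/\beta^2$. For $y\ge y_0$ and $p$ near $p^0(y,\xi)$, the flow is uniformly supersonic. For small $\xi$ this follows from $p_N<e^{-1/2}$. For the other $\xi$ it holds because $q\gtrsim1$.

Let $\mathcal I=\sqrt{-q/\alpha_p}$. By (2.3), the four quantities
$$q/\beta,\qquad \beta\alpha/\varepsilon,\qquad -\beta\alpha_p/\varepsilon,\qquad \sqrt\varepsilon\,\mathcal I/\beta$$
are smooth functions of $(p,Q,\theta)$, bounded above and below by positive constants.

The characteristic speeds of (8.1) are
$$c_\pm=\varrho\big(\alpha\cos\vartheta\pm\sqrt{-q\alpha_p}\,\sin\vartheta\big)=O(\sqrt\varepsilon).$$
With $d_\pm=\partial_\xi+c_\pm\partial_y$, the system becomes
$$d_\pm p\pm\mathcal I\,d_\pm\vartheta=\mp j\varrho\,\mathcal I\alpha\sin\vartheta/y .$$

**A priori estimate.** Put $\vartheta^0=\pi/2-\phi(y)$, $\tilde\vartheta=\vartheta-\vartheta^0$ and $\tilde p=p-p^0$. Define
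$$w_\pm=\tilde p\pm\mathcal I\tilde\vartheta,\qquad R_\pm=y(\tilde p_y\pm\mathcal I\tilde\vartheta_y),\qquad N=\max_\pm\big(|w_\pm|,|R_\pm|\big).$$
Assume that $N$ is below a small fixed constant. Since $\mathcal I\gtrsim1$, we then have $p_y,\vartheta_y,p_\xi=O(1/y)$.

We have $p^0_\xi=-\varrho\sin\phi(\xi)\sin\vartheta^0\,\vartheta^0_y$ and $\mathcal I\alpha=O(\sqrt\varepsilon)$. Hence
$$d_\pm\tilde p\pm\mathcal I\,d_\pm\tilde\vartheta=-\varrho\,\vartheta^0_y\big(q\sin\vartheta-\sin\phi(\xi)\sin\vartheta^0\big)+O(\sqrt\varepsilon/y).$$
Since $q-\sin\phi(\xi)$ and $q_p$ are $O(\sqrt\varepsilon)$, the right side and its $y\partial_y$-derivative are $O((\sqrt\varepsilon+N)/y)$.

When we differentiate the left side in $y$, the extra terms are controlled by
$$\partial_yc_\pm=O(\sqrt\varepsilon/y),\qquad \partial_y\mathcal I=O(\mathcal I/y),\qquad \mathcal I\,d_\pm\tilde\vartheta=O(\sqrt\varepsilon/y).$$
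The last bound comes from the first equation of (8.1). We conclude that

$$d_\pm w_\pm=\tfrac12(d_\pm\log\mathcal I)(w_\pm-w_\mp)+O\big((\sqrt\varepsilon+N)/y\big), \tag{8.3}$$

and that $R_\pm$ satisfy an equation of the same form.

The function $\beta$ is increasing for small $\xi$, and $Q$ and $\theta$ have uniformly bounded variation in $\xi$. Therefore
$$d_\pm\log\mathcal I=(\beta_\xi/\beta)_++O\big(E(\xi)+1/y\big),\qquad \int_0^\infty E\,d\xi\lesssim1 .$$
As $\xi$ decreases, the nonnegative term $(\beta_\xi/\beta)_+$ moves $w_+$ and $w_-$ towards each other. So it cannot increase $\sup_y\max_\pm|w_\pm|$. The same holds for $R_\pm$.

On the shock, $\tilde p$ and $\tilde\vartheta$ are $O(\lambda^2)$ in $C^1$ and are constant for large $y$. Write $d_\pm=(\partial_\xi+\partial_y)+(c_\pm-1)\partial_y$ and use the equations. This shows that $N\lesssim\lambda^2/\sqrt\varepsilon$ on the shock.

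In the domain of dependence of a point at height $y_1$, we have $y\asymp y_1$ and $\xi\lesssim y_1$. Gronwall's inequality applied to (8.3) gives, uniformly in $y_1$,
$$N\lesssim\lambda^2/\sqrt\varepsilon\longrightarrow0 .$$
This closes the bootstrap.

**Conclusion.** A smooth solution of a strictly hyperbolic system in two variables is unique in its domain of determinacy. It continues as long as it stays bounded in $C^1$ and takes values in a compact subset of the hyperbolic region [17]. The coefficients of (8.1), written in the variables $(y,\psi)$, are smooth up to $\psi=0$. So there is a smooth supersonic solution for $0\le\xi\le y$ and $y\ge y_0+O(\sqrt\varepsilon)$.

We recover $x$ from (8.2). Since $x_\psi<0$, the coordinates $(y,\psi)$ map diffeomorphically onto the region between the shock and the streamline $\psi=0$. This streamline defines the body $B_\varepsilon$. Its inclination is $\vartheta^0+o(1)$, uniformly in $y$.

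By uniqueness, the new solution agrees with that of Theorem 1 for heights in any compact subinterval of $(Y(\ell_0),Y(\ell_2))$, once $\varepsilon$ is small. The two therefore join smoothly, and $B_\varepsilon$ coincides with the given body for $|s|\le\ell$.

If $j=0$, constants solve (8.1). So $\vartheta$ is constant for large $y$, and the body is straight there. ∎
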